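\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The $G$-closure is computable: Representative volumes of universal size for arbitrarily slowly decaying correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every stationary ergodic uniformly elliptic medium can be matched by a periodic pattern of $N^d$ pixels of the same materials, with an error of at most $C(\log N)^{-1/16}$ in the homogenized tensor and in the distribution of the materials. No decay of correlations is assumed, and an example shows that a logarithmic rate is unavoidable. It follows that the $G$-closure of finitely many phases can be computed to any prescribed accuracy, in every dimension and also for systems such as elasticity. We also obtain a rate for the finite element approximation of general quasiconvex envelopes. The proof rests on the extended corrector and on the fact that quasiconvexity can be tested, up to a small error, on an explicit number of Fourier modes.
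\end{abstract}

\section{Introduction}

We study linear elliptic systems
\begin{equation}\label{eq}
-\nabla\cdot a\nabla u=0
\end{equation}
for maps $u:\R^d\to\R^m$. The coefficient field $a$ takes values in a compact set $\cP$ of uniformly elliptic tensors, the \emph{phases}. If $a$ is drawn from a stationary and ergodic ensemble, then at large scales the medium responds like a constant tensor $a_{hom}$. The \emph{$G$-closure problem} asks which tensors $a_{hom}$ can be produced from given phases in given proportions.

\medskip

Our aim is to bound the complexity of the microstructures that are needed to produce them. We show that, up to an error $\varepsilon$, a periodic pattern with $\exp(C\varepsilon^{-16})$ pixels per side always suffices. The $G$-closure problem thereby becomes a finite computation at each level of accuracy.

\medskip

We were led to this question by the work of Fischer and Otto \cite{FO}, who sought a quantitative theory of homogenization under as little decorrelation as possible. For Lipschitz images of Gaussian fields whose covariance decays like $|x|^{-\beta}$, with $\beta$ small, they showed that the corrector is sublinear at essentially the rate $r^{-\beta/2}$. A sample of size polynomial in $1/\varepsilon$ then determines $a_{hom}$ up to $\varepsilon$. The quantitative theory now covers wide classes of mixing conditions and high contrast \cite{GNO,AK,AKL}. Its rates necessarily deteriorate as the correlations grow longer, since ergodic averages may converge arbitrarily slowly. On the other hand, a carefully selected representative volume can outperform a random sample \cite{Fi}. We show that a \emph{designed} representative volume achieves a rate that does not depend on the ensemble at all.

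\medskip

Let us review what is known about the $G$-closure. It was determined for two isotropic conductors by Murat and Tartar and by Lurie and Cherkaev, and has since been found in a number of other special cases; see \cite{All,Mil}, and \cite{Mil2} for long-standing open ones. The classical strategy is to match an outer bound with an explicit construction, typically a laminate. Laminates do not suffice in general \cite{Mil,Gr}. Periodic media do: they are dense in the $G$-closure by a theorem of Dal Maso and Kohn, see \cite{Rai}, and by \cite{BP} in the random setting. By compactness, some finite resolution therefore achieves any given accuracy. This argument gives no bound on the resolution. A search through finer and finer patterns yields inner approximations, but no way to tell how much is still missing.

\medskip

The same obstacle appears in the calculus of variations. Morrey's quasiconvexity \cite{Mor} is not implied by rank-one convexity \cite{Sv} and has no local characterization \cite{Kr} if $m\ge3$, and the lack of methods to verify it is a well-known problem \cite{Ball}. Finite element minima converge to the quasiconvex envelope \cite{BC}. Rates have been obtained when optimal microstructures are known explicitly, for instance for finite laminates \cite{Lus} and for Tartar's square \cite{Ch}; see also \cite{RT}. We are not aware of an earlier rate, or of an algorithm with guaranteed accuracy, for general quasiconvex envelopes or general $G$-closures.

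\medskip

We supply both, and we show that a power of the logarithm is the correct type of rate. We do not determine the best power. Nor do we obtain a closed formula for the $G$-closure or a practical algorithm: the number of patterns to be examined is doubly exponential in a power of $1/\varepsilon$.

\medskip

The difficulty is that a microstructure may spread its energy over arbitrarily many length scales. We cut the scales into blocks of bounded width, and then show that a bounded number of blocks is enough. Several classical devices enter. We iterate a relaxation operator as Kohn and Strang \cite{KS} do for laminates, and we smooth an approximate subsolution as Krylov \cite{Kry} does for Bellman equations. Second derivatives are controlled through semiconcavity, in the spirit of \cite{BKK}. The lower bound combines M\"uller's use of the Haar basis for nearly diagonal gradients \cite{Mu} with a bi-martingale \cite{AH} modelled on the protocol for the AND function in information complexity \cite{BGPW}.

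\medskip

To pass from gradients to homogenized tensors we use the extended corrector, which we now recall. Let $\{e_i\}$ be an orthonormal basis of $\M:=\R^{m\times d}$; a tensor is a linear map of $\M$. Consider $\R^m$-valued fields $\phi_i$ and $\sigma_{ijk}=-\sigma_{ikj}$, $1\le j,k\le d$, and let $\nabla\cdot\sigma_i$ be the matrix with $j$-th column $\sum_k\partial_k\sigma_{ijk}$. With such a pair $(\phi,\sigma)$ and a constant tensor $A$ we associate the tensor fields
\begin{equation}\label{EJ}
Ee_i:=e_i+\nabla\phi_i,\qquad Je_i:=Ae_i+\nabla\cdot\sigma_i .
\end{equation}
Then $Ee_i$ is curl-free and $Je_i$ is divergence-free. The extended corrector of $a$ is a pair for which
\begin{equation}\label{cor}
J=aE\qquad\text{with }A=a_{hom}.
\end{equation}
For every stationary ergodic ensemble there is such a pair with a stationary, square integrable gradient \cite[Lemma 1]{GNO}. Almost surely it is sublinear: its mean square oscillation on $\{|x|\le R\}$ is $o(R^2)$. For periodic $a$ we take the periodic corrector $\phi$ and $\sigma_{ijk}=\partial_jv_{ik}-\partial_kv_{ij}$, where $v_{ij}$ is the $j$-th column of the periodic solution of $-\Delta v_i=a(e_i+\nabla\phi_i)-a_{hom}e_i$. In this gauge
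\begin{equation}\label{gauge}
(d\sigma)_{ijkl}:=\partial_l\sigma_{ijk}+\partial_j\sigma_{ikl}+\partial_k\sigma_{ilj}=0 .
\end{equation}

\medskip

{\bf Notation.} All phases $b\in\cP$ satisfy, for a fixed $\lambda\in(0,1)$,
\begin{equation}\label{ell}
\xi\cdot b\xi\ge\lambda|\xi|^2,\qquad|b\xi|\le|\xi|\qquad\text{for all }\xi\in\M .
\end{equation}
They need not be symmetric. Periodic means $\mathbb{Z}^d$-periodic. Integrals without a domain are over $(0,1)^d$, and $\|\cdot\|$ is the $L^2$-norm on this cube. We write $\law(b)$ for the distribution of the values of a field $b$ on $(0,1)^d$, and
\[
W(\mu,\nu):=\sup\Big\{\int c\,d(\mu-\nu):c\text{ is $1$-Lipschitz}\Big\}
\]
for the Wasserstein distance. An \emph{$N$-pixel field} is a periodic field that is constant on each cube of the grid $N^{-1}\mathbb{Z}^d$. We use three classes of periodic $\R^m$-valued maps:
\begin{itemize}
\item $\cT_K$, the trigonometric polynomials with frequencies $k\in\mathbb{Z}^d$, $|k|\le K$;
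\item $X_N$, the periodic extensions of $\psi\in C_c^\infty((0,1)^d)$ with $|\nabla^2\psi|\le N$;
\item $S_h$, the continuous piecewise affine maps on the standard triangulation of the grid $h\mathbb{Z}^d$, where $1/h\ge2$ is an integer.
\end{itemize}
For $F\in\M$ let $w(F):=(1+|F|^2)^{1/2}$. For continuous $f:\M\to\R$ let
\[
Qf(F):=\inf_{\varphi\text{ smooth, periodic}}\int f(F+\nabla\varphi),\qquad
Q_hf(F):=\inf_{\psi\in S_h}\int f(F+\nabla\psi).
\]
The function $f$ is \emph{quasiconvex} if $Qf=f$. For $f\ge0$, $Qf$ is the quasiconvex envelope \cite{Dac}. If $|f|\le Cw^p$, periodic $W^{1,p}$-maps may be used in $Qf$, by density. A \emph{null Lagrangian} is here a linear combination $\ell$ of constants, entries and $2\times2$ minors, so that $\int\ell(F+\nabla\varphi)=\ell(F)$.

Constants $C$, and those implicit in $\lesssim$, depend only on the dimensions and on the parameters $\lambda,\Lambda,p$ of the statement at hand. None of them is obtained by a compactness argument.

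\section{Main Results and Structure of Proof}

A stationary ergodic ensemble with values in $\cP$ determines a pair $(\mu,a_{hom})$, where $\mu$ is the distribution of $a(0)$. The \emph{$G$-closure} $\cG(\cP)$ is the closure of the set of these pairs. A periodic field becomes such an ensemble after a uniformly distributed shift, with $\mu=\law(a)$. Hence $\cG(\cP)$ contains the set $\cG_N(\cP)$ of pairs generated by $N$-pixel fields with values in $\cP$.

\begin{theorem}\label{main}
Let $d\ge2$, $m\ge1$, and let $\cP$ be a compact set of tensors satisfying \eqref{ell}.
\begin{itemize}
\item[i)] For every $(\mu,A)\in\cG(\cP)$ and every integer $N\ge2$ there is an $N$-pixel field $a'$ with values in $\cP$ such that
\begin{equation}\label{rate}
W(\law(a'),\mu)+|a'_{hom}-A|\le C(d,m,\lambda)\,(\log N)^{-1/16}.
\end{equation}
\item[ii)] For $d=2$, $m=3$ and some $\lambda>0$, there are a compact set $\cP$ of symmetric tensors, a pair $(\mu,A)\in\cG(\cP)$ and $c>0$ with the following property. For all large $N$ and all $N$-pixel fields $a'$ with values in $\cP$, the left-hand side of \eqref{rate} is at least $c(\log N)^{-12}$.
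\end{itemize}
\end{theorem}

Thus $\cG_N(\cP)$ is an inner bound for the $G$-closure, and an explicit neighborhood of it is an outer bound. Since $\cP$ may be infinite, polycrystals are included. So is linear elasticity, where one only has $\xi\cdot b\xi\ge\lambda|\xi^{sym}|^2$. Indeed, adding the null Lagrangian $\frac\lambda2((\tr\xi)^2-\tr\xi^2)$ to every phase gives \eqref{ell} after normalization, leaves \eqref{eq} unchanged, and shifts $a_{hom}$ by the same constant tensor.

\begin{corollary}\label{comp}
Fix $d,m,\lambda$. There is an algorithm whose input consists of distinct rational tensors $b_1,\dots,b_k$ satisfying \eqref{ell}, rational volume fractions $\theta_i>0$ with sum $1$, and a rational $\varepsilon>0$, and whose output is a finite set within Hausdorff distance $\varepsilon$ of
\[
\cG_\theta:=\Big\{A:\Big(\sum_i\theta_i\delta_{b_i},A\Big)\in\cG(\{b_1,\dots,b_k\})\Big\}.
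\]
\end{corollary}

Our second theorem is the counterpart for gradient distributions and nonconvex energies.

\begin{theorem}\label{qc}
Let $d\ge2$ and $m\ge1$.
\begin{itemize}
\item[i)] For every periodic map $\varphi$ with $|\nabla\varphi|\le1$ and every $h$ there is $\psi\in S_h$ with
\[
|\nabla\psi|\lesssim1,\qquad W(\law(\nabla\psi),\law(\nabla\varphi))\lesssim|\log h|^{-1/16}.
\]
\item[ii)] Let $1<p<\infty$, and let $f:\M\to\R$ satisfy $w^p\le f\le\Lambda w^p$ and $|f(F)-f(G)|\le\Lambda(w(F)+w(G))^{p-1}|F-G|$. Then
\[
Qf\le Q_hf\le(1+C|\log h|^{-\alpha})\,Qf
\]
with $\alpha=\alpha(d,m,p,\Lambda)>0$. If $p=2$ and $f-\Lambda|\cdot|^2$ is concave, one may take $\alpha=1/8$.
\end{itemize}
\end{theorem}

The value $Q_hf(F)$ is the minimum of a coercive, locally Lipschitz function of finitely many variables. So $Qf$ is computable whenever $f$ is.

\medskip

The first step towards these results is a test for quasiconvexity that involves only finitely many modes.

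\begin{proposition}\label{test}
Let $g\in C^2(\M)$ with $|D^2g|\le1$, let $0<\varepsilon\le\frac12$, and let $K\ge\exp(C\varepsilon^{-2}\log\frac1\varepsilon)$ with $C=C(d,m)$ large enough. If
\[
\int g(F+\nabla\psi)\ge g(F)\qquad\text{for all }F\in\M,\ \psi\in\cT_K,
\]
then $g+\varepsilon|\cdot|^2$ is quasiconvex.
\end{proposition}

We call $f:\M\to\R$ \emph{$\Lambda$-admissible} if
\[
w^2\le f\le\Lambda w^2\qquad\text{and}\qquad f-\Lambda|\cdot|^2\text{ is concave.}
\]
This class is stable under infima and averages. Concavity and quadratic growth give
\begin{equation}\label{lip}
|f(F)-f(G)|\lesssim(w(F)+w(G))|F-G| .
\end{equation}
For an integer $K\ge2$, relaxation by one block of scales is described by
\[
Tf(F):=\min_{\psi\in\cT_K}\int f(F+\nabla\psi).
\]
We have $Tf\le f$, and
\begin{equation}\label{pyth}
\int w(F+\nabla\psi)^2=w(F)^2+\|\nabla\psi\|^2
\end{equation}
shows that the minimum is attained and that $T$ preserves $\Lambda$-admissibility.

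\medskip

We do not know whether a given iterate $T^nf$ nearly passes the test of Proposition \ref{test}. The average of the first $n$ iterates does, but only up to an additive error of order $1/n$. Such an error could accumulate over arbitrarily many scales. The next lemma turns it into an error proportional to the energy of the perturbation. The idea is that a sum of independent random translates of $\psi\in\cT_K$ has larger energy but still lies in $\cT_K$.

\begin{lemma}\label{reg}
Let $0<\eta\le\frac12$ and let $g$ be $\Lambda$-admissible with
\begin{equation}\label{add}
\int g(F+\nabla\psi)\ge g(F)-\Lambda\eta^5w(F)^2\qquad\text{for all }F\in\M,\ \psi\in\cT_K .
\end{equation}
Then there is a smooth $\tilde g$ with $|\tilde g-g|\lesssim\eta^2w^2$, $|D^2\tilde g|\lesssim1$ and
\begin{equation}\label{mult}
\int\tilde g(F+\nabla\psi)\ge\tilde g(F)-C\eta\|\nabla\psi\|^2\qquad\text{for all }F\in\M,\ \psi\in\cT_K .
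\end{equation}
\end{lemma}

The iterates are realized by maps of controlled complexity. Set
\[
f_N(F):=\inf\Big\{\int f(F+\nabla\psi):\psi\in X_{Nw(F)}\Big\}.
\]

\begin{lemma}\label{real}
If $f$ is $\Lambda$-admissible and $N\ge(CK^{5d+7})^n$, then
\[
f_N\le(1+C/K)^n\,T^nf .
\]
\end{lemma}

These three statements combine to our central estimate.

\begin{proposition}\label{relax}
If $f$ is $\Lambda$-admissible and $N\ge2$, then
\[
f_N\le\big(1+C(\log N)^{-1/8}\big)\,Qf .
\]
\end{proposition}

Constraints on the distribution of the phases are handled with Lagrange multipliers.

\begin{lemma}\label{incl}
Let $\mathcal B\subset\R^q$ be compact with diameter at most $\Lambda$. Let $e:\M\times\mathcal B\to[0,\infty)$ be continuous, and let $\ell$ be a null Lagrangian such that $e(\cdot,b)+\ell$ is $\Lambda$-admissible for every $b\in\mathcal B$. Suppose that $e(\nabla\varphi,b)=0$ a.e.\ for a periodic $H^1$-map $\varphi$ and a periodic $\mathcal B$-valued field $b$. Then for every integer $N\ge2$ there are $\psi\in X_N$ and a $\mathcal B$-valued $N$-pixel field $b'$ with
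\[
\int e(\nabla\psi,b')+W(\law(b'),\law(b))\lesssim(\log N)^{-1/8}.
\]
\end{lemma}

We apply Lemma \ref{incl} to $\varphi=(\phi,\sigma)$, since \eqref{cor} and \eqref{gauge} are pointwise conditions on $\nabla(\phi,\sigma)$. An approximate solution of \eqref{cor} determines the homogenized tensor by the following standard estimate.

\begin{lemma}\label{stab}
Let $a$ be a periodic field with values satisfying \eqref{ell}. Let $E,J$ be given by \eqref{EJ} for any tensor $A$ and any periodic $H^1$-pair $(\phi,\sigma)$. Then $|a_{hom}-A|\lesssim\|J-aE\|$.
\end{lemma}

\section{Frequency Localization and Quantitative Relaxation}

For $g\in C^2(\M)$ with $|D^2g|\lesssim1$ we use the remainder
\[
R(F,G):=g(F+G)-g(F)-Dg(F)\cdot G .
\]
Taylor's formula and differentiation in each variable give
\begin{align}
|R(F,G)|&\lesssim|G|^2,\label{R1}\\
|R(F,G)-R(F',G)|&\lesssim|F-F'|\,|G|,\label{R2}\\
|R(F,G)-R(F,G')|&\lesssim(|G|+|G'|)\,|G-G'|.\label{R3}
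\end{align}
For constant $F$ and periodic $\varphi$ we have $\int g(F+\nabla\varphi)-g(F)=\int R(F,\nabla\varphi)$.

\subsection{Testing quasiconvexity on finitely many modes}

\begin{proof}[Proof of Proposition \ref{test}]
Let $0<\delta\le\frac12$, and set $M:=\lceil\delta^{-2}\rceil$, $L:=\lceil\delta^{-3}\rceil$ and $S:=L^{2M}$. We show that $K\ge S$ implies
\begin{equation}\label{goal}
\int R(F,\nabla\varphi)\ge-C\delta\|\nabla\varphi\|^2
\end{equation}
for all $F\in\M$ and all trigonometric polynomials $\varphi$. The proposition follows by density, with $\delta=\varepsilon/C$.

\medskip

We first treat one block. Let $\rho>0$, let $v$ be a trigonometric polynomial with frequencies in $\{L^2\rho<|k|\le S\rho\}$, and let $H$ be a smooth periodic $\M$-valued field. We claim that
\begin{equation}\label{block}
\int g(H+\nabla v)-\int g(H)\ge-C\delta\big(\|\nabla v\|^2+\rho^{-2}\|\nabla H\|^2\big).
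\end{equation}
For the linear term, integration by parts gives
\[
\Big|\int Dg(H)\cdot\nabla v\Big|\lesssim\|\nabla H\|\,\|v\|\le L^{-2}\rho^{-1}\|\nabla H\|\,\|\nabla v\| .
\]
For the remainder, let $r:=(L\rho)^{-1}$ and $v_z(y):=r^{-1}v(z+ry)$ for $y,z\in(0,1)^d$. Denote the $L^2$-norm in $(y,z)$ by $\|\cdot\|_*$; derivatives of $v_z$ refer to $y$. By periodicity,
\[
\int R(H,\nabla v)=\iint R\big(H(z+ry),\nabla v_z(y)\big)\,dy\,dz .
\]
Also $\int|\nabla v_z(y)|^2dz=\|\nabla v\|^2$ for every $y$, and
\begin{gather*}
\|v_z\|_*\le L^{-1}\|\nabla v\|,\qquad\|\nabla^2v_z\|_*\lesssim SL^{-1}\|\nabla v\|,\\
\|H(z+ry)-H(z)\|_*\lesssim L^{-1}\rho^{-1}\|\nabla H\| .
\end{gather*}
Put $s:=L^{-2/3}$. Choose $\zeta\in C_c^\infty((0,1)^d;[0,1])$ with $|\{\zeta\ne1\}|\lesssim s$ and $|\nabla^j\zeta|\lesssim s^{-j}$ for $j=1,2$. Since $S\ge L^2$,
\begin{align*}
\|\nabla(\zeta v_z)-\nabla v_z\|_*&\lesssim\big(s^{1/2}+(sL)^{-1}\big)\|\nabla v\|\lesssim\delta\|\nabla v\|,\\
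\|\nabla^2(\zeta v_z)\|_*&\lesssim SL^{-1}\|\nabla v\| .
\end{align*}
Extend $\zeta v_z$ periodically in $y$, and let $\psi_z$ be its orthogonal projection onto $\cT_K$. As $K\ge S$, the last two estimates yield $\|\nabla\psi_z-\nabla v_z\|_*\lesssim\delta\|\nabla v\|$. By hypothesis, $\int R(H(z),\nabla\psi_z(y))\,dy\ge0$ for every $z$. Hence \eqref{R2} and \eqref{R3} give
\[
\int R(H,\nabla v)\ge-CL^{-1}\rho^{-1}\|\nabla H\|\,\|\nabla v\|-C\delta\|\nabla v\|^2,
\]
which proves \eqref{block}.

\medskip

Now let $\varphi$ be given, without loss of generality of mean zero. Sort the shells $\{L^{2i}<|k|\le L^{2i+2}\}$, $i\in\mathbb Z$, according to the residue of $i$ modulo $M$. One class, say that of $i_0$, carries at most the fraction $1/M\le\delta^2$ of $\|\nabla\varphi\|^2$. By \eqref{R3}, deleting these frequencies changes the left-hand side of \eqref{goal} by at most $C\delta\|\nabla\varphi\|^2$. What remains is a finite sum $\sum_jv_j$, where $v_j$ has frequencies in $\{L^2\rho_j<|k|\le S\rho_j\}$ and $\rho_j:=L^{2i_0}S^j$.

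The field $H_j:=F+\sum_{i<j}\nabla v_i$ has frequencies $|k|\le\rho_j$. Since $\sum_{j:\rho_j\ge|k|}|k|^2\rho_j^{-2}\le2$, Parseval's identity gives
\[
\sum_j\big(\|\nabla v_j\|^2+\rho_j^{-2}\|\nabla H_j\|^2\big)\lesssim\|\nabla\varphi\|^2 .
\]
We apply \eqref{block} to $(H_j,v_j,\rho_j)$ and sum over $j$. The left-hand sides telescope, and \eqref{goal} follows.
\end{proof}

\subsection{From additive to relative errors}

\begin{proof}[Proof of Lemma \ref{reg}]
\emph{Step 1: Smoothing.} Let $\Phi_t$ be the centered Gaussian density on $\M$ with covariance $t\operatorname{Id}$. Set $u(\cdot,t):=g*\Phi_t$, so that $\partial_tu=\frac12\Delta u$. For independent standard Gaussian vectors $Z_j,Z_j'\in\R^m$, the random map
\[
\psi(x):=\frac{\sqrt t}{2\pi}\sum_{j=1}^d\big(Z_j\sin2\pi x_j+Z_j'\cos2\pi x_j\big)
\]
lies in $\cT_K$, and $\nabla\psi(x)$ has density $\Phi_t$ for every $x$. Averaging \eqref{add} over this $\psi$ gives the lower bound in
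\begin{equation}\label{close}
-\Lambda\eta^5w(F)^2\le u(F,t)-g(F)\le\Lambda md\,t .
\end{equation}
The upper bound is Jensen's inequality for $g-\Lambda|\cdot|^2$.

The distribution $2\Lambda\operatorname{Id}-D^2g$ is a positive semidefinite matrix-valued measure, so it is dominated by its trace $\nu$. We have $\nu*\Phi_s=2\Lambda md-2\partial_su$, and \eqref{close} implies
\[
\int_0^{2t}\nu*\Phi_s(F)\,ds\lesssim t+\eta^5w(F)^2 .
\]
For $0\le j\le4$ and $s\in[\frac32t,2t]$ we have $|D^j\Phi_t|\lesssim t^{-j/2}\Phi_s$. Averaging over these $s$, we obtain
\begin{equation}\label{der}
|D^ju(F,t)|\lesssim t^{1-j/2}\qquad\text{for }2\le j\le6\text{ and }t\ge\tfrac19\eta^2w(F)^2 .
\end{equation}
Define
\[
\tau(F):=\eta^2w(F)^2,\qquad\tilde g(F):=u(F,\tau(F)).
\]
Then $|\tilde g-g|\lesssim\eta^2w^2$ by \eqref{close}. Note that $|D\tau|\lesssim\eta\sqrt\tau$, $|D^2\tau|\lesssim\eta^2$ and $D^3\tau=0$. The chain rule, the heat equation and \eqref{der} therefore give
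\begin{equation}\label{der2}
|D^2\tilde g|\lesssim1,\qquad|D^3\tilde g|\lesssim(\eta w)^{-1}.
\end{equation}

\medskip

\emph{Step 2: The error due to the varying smoothing scale.} From now on fix $F$, and write $w=w(F)$ and $\tau=\tau(F)$. We claim that for all $G\in\M$
\begin{equation}\label{comm}
\big|\tilde g(F+G)-u(F+G,\tau)-\eta^2\Delta u(F,\tau)\,F\cdot G\big|\lesssim\eta|G|^2 .
\end{equation}
If $|G|>w/2$, then by \eqref{close} and \eqref{der} both the difference of the first two terms and the third term are $O(\eta^2|G|^2)$. If $|G|\le w/2$, we write
\[
\tilde g(F+G)-u(F+G,\tau)=\frac12\int_\tau^{\tau(F+G)}\Delta u(F+G,t)\,dt .
\]
Here $\tau(F+G)-\tau=\eta^2(2F\cdot G+|G|^2)=O(\eta^2w|G|)$. By \eqref{der}, the integrand equals $\Delta u(F,\tau)+O(|G|/(\eta w))$. This proves \eqref{comm}.

Convolving \eqref{add} with $\Phi_\tau$ gives $\int u(F+\nabla\psi,\tau)\ge\tilde g(F)-C\eta^5w^2$. Since $\int\nabla\psi=0$, we infer from \eqref{comm} that
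\begin{equation}\label{mixed}
\int\tilde g(F+\nabla\psi)-\tilde g(F)\ge-C\eta^5w^2-C\eta\|\nabla\psi\|^2\qquad\text{for all }\psi\in\cT_K .
\end{equation}

\medskip

\emph{Step 3: Amplification.} Let $R$ be the remainder of $\tilde g$. For all $F',G\in\M$,
\begin{equation}\label{R4}
|R(F',G)-R(F,G)|\lesssim\frac{|F'-F|}{\eta w}\,|G|^2 .
\end{equation}
This follows from \eqref{R1} if $|F'-F|>w/4$, from \eqref{R2} if $|G|>w/4$, and from the third derivative bound in \eqref{der2} otherwise.

Let $\psi\in\cT_K$ with $\delta:=\|\nabla\psi\|>0$, and set $k:=\lceil\eta^4w^2/\delta^2\rceil$. Let $x,x_1,\dots,x_k$ be independent and uniformly distributed in $(0,1)^d$. The matrices $G_i:=\nabla\psi(x+x_i)$ are independent and centered, with distribution $\law(\nabla\psi)$. Put $Y_i:=G_1+\dots+G_i$ and $Y_0:=0$. Applying \eqref{mixed} to $\sum_i\psi(\cdot+x_i)\in\cT_K$ and averaging, we get
\[
\mathbb E\,\tilde g(F+Y_k)-\tilde g(F)\ge-C\eta^5w^2-C\eta k\delta^2\ge-C\eta k\delta^2 .
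\]
For $i<k$ we have $\mathbb E|Y_i|\le\sqrt{k-1}\,\delta\le\eta^2w$. Hence, by independence and \eqref{R4},
\[
\mathbb E\,\tilde g(F+Y_k)-\tilde g(F)=\sum_{i=0}^{k-1}\mathbb E\,R(F+Y_i,G_{i+1})\le k\int R(F,\nabla\psi)+C\eta k\delta^2 .
\]
Comparing the two estimates and dividing by $k$ gives \eqref{mult}.
\end{proof}

\subsection{Construction of the microstructure}

\begin{proof}[Proof of Lemma \ref{real}]
We use induction on $n$; the case $n=0$ is the inequality $f_1\le f$. Set $g:=T^nf$, and suppose that $f_N\le\kappa g$ for some $\kappa,N\ge1$. It suffices to show that $f_{N'}\le\kappa(1+C/K)Tg$ for $N'=CK^{5d+7}N$.

Fix $F$, write $w=w(F)$, and set $M:=K^{d+1}w$ and $L:=K^{2d+3}$. Then $M^2/L=w^2/K$. Let $\psi\in\cT_K$ be a minimizer for $Tg(F)$ with mean zero. By \eqref{pyth} we have $\|\nabla\psi\|\lesssim w$, and summing the Fourier series gives $|\psi|+|\nabla\psi|+|\nabla^2\psi|\lesssim M$.

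Choose $\zeta\in C_c^\infty((0,1)^d)$ equal to $1$ on $[\frac1L,1-\frac1L]^d$, with $|\nabla^j\zeta|\lesssim L^j$ for $j\le2$. The map $\chi:=\zeta L^{-1}\psi(L\,\cdot)$ satisfies $|\nabla\chi|\lesssim M$ and $|\nabla^2\chi|\lesssim LM$. Since $[\frac1L,1-\frac1L]^d$ consists of full periods of $\psi(L\,\cdot)$,
\begin{equation}\label{outer}
\int g(F+\nabla\chi)\le Tg(F)+Cw^2/K .
\end{equation}

Divide the unit cube into cubes $P=x_P+(0,L^{-2})^d$, and let $F_P:=F+\nabla\chi(x_P)$. Then $w(F_P)\lesssim M$, and $|F+\nabla\chi-F_P|\lesssim M/L$ on $P$. Choose $\psi_P\in X_{Nw(F_P)}$ with $\int f(F_P+\nabla\psi_P)\le f_N(F_P)+1/K$. From $f_N\le f$ and \eqref{pyth} we get $\|\nabla\psi_P\|\lesssim M$. Define
\[
\Psi(x):=\chi(x)+L^{-2}\psi_P(L^2(x-x_P))\qquad\text{for }x\in P .
\]
This map is smooth and compactly supported, and $|\nabla^2\Psi|\lesssim L^2NM=K^{5d+7}Nw$. So $\Psi\in X_{N'w}$. Using \eqref{lip} for $f$ and for $g$, and then \eqref{outer}, we find
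\begin{align*}
\int f(F+\nabla\Psi)&\le\sum_P|P|\,f_N(F_P)+Cw^2/K\\
&\le\kappa\sum_P|P|\,g(F_P)+Cw^2/K\le\kappa\big(Tg(F)+Cw^2/K\big).
\end{align*}
As $w^2\le Tg(F)$, the induction step is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relax}]
Let $0<\eta\le\frac12$, $n:=\lceil\eta^{-5}\rceil$ and $K:=\lceil\exp(C\eta^{-2}\log\frac1\eta)\rceil$, with $C\ge1$ as in Proposition \ref{test}. The function
\[
g:=\frac1n\sum_{k=0}^{n-1}T^kf
\]
is $\Lambda$-admissible, and $T^nf\le g\le f$. For $\psi\in\cT_K$,
\[
\int g(F+\nabla\psi)\ge\frac1n\sum_{k=0}^{n-1}T^{k+1}f(F)=g(F)-\frac{f(F)-T^nf(F)}n,
\]
so \eqref{add} holds. Let $\tilde g$ be given by Lemma \ref{reg}. By \eqref{mult}, Proposition \ref{test} applies with $\varepsilon=\eta$ to a fixed multiple of $\tilde g+C\eta|\cdot|^2$. Hence $\tilde g+C\eta|\cdot|^2$ is quasiconvex for a larger $C$. For every smooth periodic $\varphi$ we deduce, with the help of \eqref{pyth},
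\begin{align*}
T^nf(F)\le g(F)&\le\int\tilde g(F+\nabla\varphi)+C\eta\big(w(F)^2+\|\nabla\varphi\|^2\big)\\
&\le(1+C\eta)\int f(F+\nabla\varphi).
\end{align*}
Thus $T^nf\le(1+C\eta)Qf$. Since $n/K\lesssim\eta$ and $n\log K\lesssim\eta^{-8}$, Lemma \ref{real} gives $f_N\le(1+C\eta)Qf$ whenever $\log N\ge C\eta^{-8}$. This is the assertion for large $N$. For the remaining $N$ we use $f_N\le f\le\Lambda w^2\le\Lambda Qf$.
\end{proof}

\subsection{Prescribing the phase distribution and the effective tensor}

\begin{proof}[Proof of Lemma \ref{incl}]
Integrating $e(\nabla\varphi,b)+\ell(\nabla\varphi)\ge1$ gives $\ell(0)\ge1$, so $e(0,\cdot)\le\Lambda$. We call $\psi=0$, together with a fixed constant field $b'$, the \emph{trivial pair}. It settles the case of bounded $N$. For large $N$ set $n:=\lfloor N^{1/5}\rfloor$, $\varepsilon:=(\log n)^{-1/8}$ and $\mu:=\law(b)$.

Let $\mathcal C$ be the set of $1$-Lipschitz functions $c:\mathcal B\to[0,\Lambda]$. It is convex and compact in the uniform norm. For $c\in\mathcal C$, the function
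\[
f^c(G):=\min_{\beta\in\mathcal B}\big(e(G,\beta)+\ell(G)+c(\beta)\big)
\]
is $2\Lambda$-admissible, and testing with $\varphi$ shows $Qf^c(0)\le\ell(0)+\int c\,d\mu$. Proposition \ref{relax} provides $\psi\in X_n$ with
\[
\int f^c(\nabla\psi)\le\ell(0)+\int c\,d\mu+C\varepsilon .
\]
On each cube of the grid $n^{-3}\mathbb Z^d$, let $b'$ be a minimizing $\beta$ for the value of $\nabla\psi$ at the center. We have $|\nabla\psi|\lesssim n$, and $\nabla\psi$ oscillates by $O(n^{-2})$ on the cube. By \eqref{lip} this choice costs $O(1/n)$. Since $\int\ell(\nabla\psi)=\ell(0)$, we obtain
\begin{equation}\label{lagr}
\int e(\nabla\psi,b')+\int c\,d(\law(b')-\mu)\le C\varepsilon .
\end{equation}

Let $\mathcal S$ be the set of all $(\mathcal E,\nu)=(\int e(\nabla\psi,b'),\law(b'))$, where $\psi\in X_n$ and $b'$ is a $\mathcal B$-valued $n^3$-pixel field. The expression $\mathcal E+\int c\,d(\nu-\mu)$ is affine in $(\mathcal E,\nu)$, and affine and continuous in $c$. By \eqref{lagr} and the minimax theorem \cite{Fan}, there is a finite convex combination of points $(\mathcal E_i,\nu_i)\in\mathcal S$ with
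\begin{equation}\label{mix}
\sum_it_i\mathcal E_i+W\Big(\sum_it_i\nu_i,\mu\Big)\le C\varepsilon .
\end{equation}
Partition $\mathcal B$ into $k\lesssim\varepsilon^{-q}$ sets of diameter at most $\varepsilon$. By Carath\'eodory's theorem, a combination of at most $k+2$ of the points has the same energy and gives the same mass to each of these sets. So we may assume that \eqref{mix} has at most $k+2$ terms.

Divide the unit cube into $n^d$ equal subcubes. On $\lfloor t_in^d\rfloor$ of them, place a copy of the $i$-th pair, rescaled so as to preserve the values of the gradient. Use the trivial pair on the rest, which has volume at most $(k+2)n^{-d}\lesssim\varepsilon$. This gives a map in $X_{n^2}$ and an $n^4$-pixel field that satisfy the desired estimate. Finally, shrink this pair by the factor $n^4/N$, and pack $\lfloor N/n^4\rfloor^d$ copies into the unit cube along the grid $N^{-1}\mathbb Z^d$. The remaining volume is $O(1/n)$, and there we use the trivial pair again.
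\end{proof}

\begin{proof}[Proof of Lemma \ref{stab}]
Let $\hat E$ be the field \eqref{EJ} of the true corrector of $a$, so that $a_{hom}=\int a\hat E$. The fields $(\hat E-E)e_i$ are gradients of periodic maps, while $a\hat Ee_i$ and $Je_i$ are divergence-free. Hence
\[
\lambda\|\hat E-E\|^2\le\int(\hat E-E):a(\hat E-E)=\int(\hat E-E):(J-aE),
\]
and $\|\hat E-E\|\lesssim\|J-aE\|$. It remains to note that $a_{hom}-A=\int a(\hat E-E)-\int(J-aE)$.
\end{proof}

\section{Proof of Main Results}

\begin{proof}[Proof of Theorem \ref{main}]
~\newline
{\bf Proof of Assertion i).} We begin with the known reduction to periodic media. Take a typical realization $a$ of a stationary ergodic ensemble, and let $a^R$ be the periodic extension of its restriction to the centered cube of side $R$. Subtract from $(\phi,\sigma)$ its average on this cube, and cut it off in a boundary layer of width $sR$. For the resulting pair and $A=a_{hom}$, the residual $J-aE$ vanishes outside the layer. Inside it is bounded by
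\[
C\big(1+|\nabla(\phi,\sigma)|+(sR)^{-1}|(\phi,\sigma)|\big).
\]
By the ergodic theorem and sublinearity, its mean square on the cube is $O(s)+o(1)$ as $R\uparrow\infty$. As $s$ is arbitrary, Lemma \ref{stab} and rescaling give $a^R_{hom}\to a_{hom}$. The distribution of the values of $a^R$ converges to that of $a(0)$, again by the ergodic theorem. We may therefore assume that $(\mu,A)=(\law(a),a_{hom})$ for a periodic field $a$. The energy estimate gives $|A|\lesssim1$.

\medskip

We view $(\phi,\sigma)$ as one map into a Euclidean space whose dimension depends only on $d$ and $m$. Let $G$ denote the variable corresponding to its gradient. Then $E$, $J$ and $d\sigma$ are affine functions of $G$. By the skew-symmetry of $\sigma$, the product $E:J$ is a null Lagrangian. Expanding the square of the expression in \eqref{gauge} gives
\[
|\nabla\sigma|^2=2|\nabla\cdot\sigma|^2+\tfrac13|d\sigma|^2+\ell_0
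\]
with the null Lagrangian
\[
\ell_0:=2\sum_{i,j,k,l}\big(\partial_j\sigma_{ijk}\cdot\partial_l\sigma_{ikl}-\partial_l\sigma_{ijk}\cdot\partial_j\sigma_{ikl}\big).
\]
Consequently $w(G)^2\le4(|E|^2+|J|^2)+\frac13|d\sigma|^2+\ell_0+C$. For $b\in\cP$, \eqref{ell} yields
\[
E:J\ge\frac\lambda2|E|^2-\frac1{2\lambda}|J-bE|^2,\qquad|J|^2\le2|E|^2+2|J-bE|^2 .
\]
Together these inequalities give $w(G)^2\le e(G,b)+\ell(G)$, where
\[
e(G,b):=C\big(|J-bE|^2+|d\sigma|^2\big),\qquad\ell:=\frac{24}\lambda E:J+\ell_0+C .
\]
Since $e(\cdot,b)+\ell$ is a quadratic polynomial with bounded coefficients, it is $\Lambda$-admissible for some $\Lambda=\Lambda(d,m,\lambda)$.

By \eqref{cor} and \eqref{gauge}, the extended corrector of $a$ satisfies $e(\nabla(\phi,\sigma),a)=0$. Lemma \ref{incl} with $\mathcal B=\cP$ gives an $N$-pixel field $a'$ and a periodic pair $(\phi',\sigma')$ whose fields $E',J'$ satisfy
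\[
\|J'-a'E'\|^2+W(\law(a'),\mu)\lesssim(\log N)^{-1/8}.
\]
Lemma \ref{stab} now implies \eqref{rate}.

\medskip

{\bf Proof of Assertion ii).} \emph{Step 1: A separately convex function.} For $z=(x,y)\in[0,2]^2$ let $\bar z:=\max\{x,y\}$ and
\[
V(z):=\bar z^3-3\bar z^2\min\{x,y\}.
\]
This function is $C^2$, with $V_{xx}=6(x-y)_+$ and $V_{yy}=6(y-x)_+$. Set $B(z,z'):=V(z')-V(z)-DV(z)\cdot(z'-z)$. For $z'=(x',y)$,
\[
B(z,z')=\int_x^{x'}6(t-y)_+(x'-t)\,dt\ge(\bar z'-\bar z)_+^3,
\]
and vertical steps obey the same bound by symmetry. Both sides are Lipschitz in $z'$. So for arbitrary $z'=(x',y')\in[0,2]^2$,
\begin{equation}\label{breg}
B(z,z')\ge(\bar z'-\bar z)_+^3-C\min\{|x'-x|,|y'-y|\}.
\end{equation}

\emph{Step 2: The measure.} Fix $n$ and start from a unit mass at $(1,1)$. For $s=1,1+\frac1n,\dots,2-\frac1n$ and $s':=s+\frac1n$, perform two splittings that preserve the barycenter. First split the mass at $(s,s)$ between $(0,s)$ and $(s',s)$. Then split the mass at $(s',s)$ between $(s',0)$ and $(s',s')$.

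The resulting measure $\nu_n$ has mass $\prod(s/s')^2=\frac14$ at $(2,2)$. We have $B=n^{-3}$ for the step from $(s,s)$ to $(s',s)$, and $B=0$ for the other three steps. Hence $0\le\int V\,d\nu_n-V(1,1)\le n^{-2}$. A weak limit point $\nu$ has barycenter $(1,1)$ and satisfies
\begin{equation}\label{nu}
\int V\,d\nu=V(1,1),\qquad\nu(\{(2,2)\})\ge\tfrac14 .
\end{equation}

Under the identification of $z$ with the matrix $\diag z$, each splitting is in a rank-one direction, so $\nu_n$ is a laminate of finite order. Such a measure is a weak limit of distributions of uniformly bounded gradients $\operatorname{Id}+\nabla\varphi$ with $\varphi$ periodic \cite{Mu2}. Projecting onto $\diag[0,2]^2$ and taking a diagonal sequence, we find periodic maps $\varphi^j$ and periodic $[0,2]^2$-valued fields $Z^j$ with
\[
\law(Z^j)\to\nu,\qquad\|\operatorname{Id}+\nabla\varphi^j-\diag Z^j\|\to0 .
\]

\emph{Step 3: The phases.} Let $\xi_1,\xi_2,\xi_3$ be the rows of $\xi\in\R^{3\times2}$. Define symmetric tensors $b_z$ by
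\[
\xi\cdot b_z\xi:=c_0\big(|\xi_1-\xi_{31}(x,0)|^2+|\xi_2-\xi_{31}(0,y)|^2+|\xi_3|^2\big).
\]
For suitable $c_0,\lambda>0$ they satisfy \eqref{ell}, and $z\mapsto b_z$ is bi-Lipschitz. Let $\cP:=\{b_z:z\in[0,2]^2\}$, and let $\mu$ be the image of $\nu$. Let $\xi^0$ have rows $(1,0),(0,1),(1,0)$. For symmetric periodic $a$,
\begin{equation}\label{var}
\xi^0\cdot a_{hom}\xi^0=\min_{\varphi\text{ periodic}}\int(\xi^0+\nabla\varphi)\cdot a(\xi^0+\nabla\varphi).
\end{equation}
We take $a=b_{Z^j}$, test with $(\varphi^j,0)$, and pass to a subsequence. This gives $(\mu,A)\in\cG(\cP)$ with $\xi^0\cdot A\xi^0\le c_0$.

\emph{Step 4: Pixel fields.} Let $Z=(X,Y)$ be an $N$-pixel field with values in $[0,2]^2$. Suppose that for $a'=b_Z$ the left-hand side of \eqref{rate} is at most $\varepsilon$, where $1/N\le\varepsilon\le1$. It suffices to prove $\varepsilon\gtrsim(\log N)^{-12}$.

Let $\nabla u=\xi^0+\nabla\varphi$ be optimal in \eqref{var} for $a'$. Since $\|\nabla u_3\|^2=1+\|\nabla u_3-(1,0)\|^2$, the bound $\xi^0\cdot a'_{hom}\xi^0\le c_0+C\varepsilon$ gives $\|\nabla u_3-(1,0)\|\lesssim\varepsilon^{1/2}$, and then
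\begin{equation}\label{diag}
\|\nabla u_1-(X,0)\|+\|\nabla u_2-(0,Y)\|\lesssim\varepsilon^{1/2}.
\end{equation}

Bisect the unit square repeatedly, alternating between the two coordinates. Let $Z_k=(X_k,Y_k)$ be the martingale of averages of $Z$ over the rectangles of the $k$-th generation. For $n:=4\lceil\log_2N\rceil$, the rectangles of generation $n$ have side at most $N^{-2}$. Hence $\int|Z_n-Z|\lesssim1/N$ and $W(\law(Z_n),\nu)\lesssim\varepsilon$.

Suppose that step $k$ bisects the second side of the rectangles $P=I_1\times I_2$. Let $H(x_2)$ be the distance from $x_2$ to $\partial I_2$. Let $\zeta(x_1)$ be a cut-off in $I_1$ with boundary layers of relative width $s\le\frac14$. Then
\[
\int_P|X_{k+1}-X_k|=\Big|\int_PXH'\Big|,\qquad\int_P\partial_1u_1\,\zeta H'=\int_P\partial_2u_1\,\zeta'H .
\]
The sides of $P$ are comparable, so $|\zeta'H|\lesssim1/s$ and
\[
\int_P|X_{k+1}-X_k|\lesssim s|P|+\int_P|X-\partial_1u_1|+\frac1s\int_P|\partial_2u_1| .
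\]
We sum over $P$, use \eqref{diag}, and take $s=\varepsilon^{1/4}/4$ to obtain $\int|X_{k+1}-X_k|\lesssim\varepsilon^{1/4}$. In the other steps the same holds for $Y$. By the martingale property, \eqref{breg} and H\"older's inequality for sums,
\begin{align*}
\int V(Z_n)-V(Z_0)&=\sum_{k<n}\int B(Z_k,Z_{k+1})\\
&\ge n^{-2}\int(\bar Z_n-\bar Z_0)_+^3-Cn\varepsilon^{1/4}.
\end{align*}
We have $|Z_0-(1,1)|\lesssim\varepsilon$. By \eqref{nu}, the left-hand side is therefore $O(\varepsilon)$, and the last integral is at least $\frac14-C\varepsilon$. Thus $n^{-2}\lesssim n\varepsilon^{1/4}$, that is, $\varepsilon\gtrsim(\log N)^{-12}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{comp}]
Let $\delta>0$ be rational. From \eqref{rate} we can compute an $N$ such that each $A\in\cG_\theta$ is within $\delta$ of $a'_{hom}$ for some $N$-pixel field $a'$ whose volume fractions satisfy $|\theta_i'-\theta_i|\le\delta$. List all $N$-pixel fields with such volume fractions.

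Conversely, let $a'$ be on the list, and let $E,J$ be the fields of its extended corrector. In each phase with $\theta_i'>\theta_i$, select a subset of measure $\theta_i'-\theta_i$ on which $|E|$ is smallest. Reassign these subsets to the other phases so as to obtain a field $a''$ with volume fractions $\theta$. Then $\|J-a''E\|^2\lesssim\delta/\min_i\theta_i$. By Lemma \ref{stab}, $a'_{hom}$ is within $C(\delta/\min_i\theta_i)^{1/2}$ of $\cG_\theta$.

It remains to approximate each $a'_{hom}$. Enumerate rational tensors $A$ and trigonometric polynomials $(\phi,\sigma)$ with rational coefficients until the inequality $\|J-a'E\|<\delta$ is verified. This terminates by density, and Lemma \ref{stab} gives $|a'_{hom}-A|\lesssim\delta$. Choosing $\delta$ small in terms of $\varepsilon$ and $\theta$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qc}]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. We use Lipschitz truncation \cite{AF}: for a periodic $W^{1,1}$-map $\varphi$ and $t>0$, there is a periodic map whose gradient is bounded by $Ct$ and equals $\nabla\varphi$ a.e.\ on $\{\mathcal M|\nabla\varphi|\le t\}$.

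\medskip

{\bf Proof of Assertion i).} Set $N:=\lceil h^{-1/3}\rceil$ and $\varepsilon:=|\log h|^{-1/8}$. Apply Lemma \ref{incl} with $\mathcal B$ the closed unit ball of $\M$, $e(G,b)=2|G-b|^2$, $\ell=3$ and $b=\nabla\varphi$. We get $\psi_0\in X_N$ and a field $|b'|\le1$ with
\[
\|\nabla\psi_0-b'\|^2+W(\law(b'),\law(\nabla\varphi))\lesssim\varepsilon .
\]
The set $\{\mathcal M|\nabla\psi_0|>2\}$ is contained in $\{\mathcal M|\nabla\psi_0-b'|>1\}$, so it has measure $O(\varepsilon)$. The truncation $\psi_1$ of $\psi_0$ at level $2$ therefore satisfies $|\nabla\psi_1|\lesssim1$ and $\|\nabla\psi_1-\nabla\psi_0\|^2\lesssim\varepsilon$.

Let $\psi_2$ be the mollification of $\psi_1$ on scale $N^{-2}$. Then $|\nabla\psi_2|\lesssim1$ and $|\nabla^2\psi_2|\lesssim N^2$. Since $|\nabla^2\psi_0|\le N$, we also have $\|\nabla\psi_2-\nabla\psi_0\|\lesssim\varepsilon^{1/2}+1/N$. The nodal interpolant $\psi\in S_h$ of $\psi_2$ satisfies $|\nabla\psi-\nabla\psi_2|\lesssim hN^2\lesssim h^{1/3}$, and so has the required properties.

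\medskip

{\bf Proof of Assertion ii).} If $f$ is $\Lambda$-admissible, the estimate with $\alpha=1/8$ follows from Proposition \ref{relax} with $N=\lceil h^{-1/2}\rceil$, nodal interpolation and \eqref{lip}.

In the general case, fix $F$ and write $w=w(F)$. Let $0<\delta\le1$, and choose a smooth periodic $\varphi$ with $\int f(F+\nabla\varphi)\le Qf(F)+\delta w^p$. Then $\int|\nabla\varphi|^p\lesssim w^p$. For $j\ge0$ let $U_j:=\{\mathcal M|\nabla\varphi|>2^jw\}\cap(0,1)^d$ and $m_j:=2^{jp}|U_j|$, and let $\varphi_j$ be the truncation of $\varphi$ at level $2^jw$. Then
\begin{equation}\label{trunc}
Qf(F)\le\int f(F+\nabla\varphi_j)\le Qf(F)+(\delta+Cm_j)w^p-\int_{U_j}f(F+\nabla\varphi).
\end{equation}
In particular $\int_{U_j}|\nabla\varphi|^p\lesssim(m_j+\delta)w^p$.

Outside $U_j$ we have $|\nabla\varphi|\le2^jw$. So for $i>j$, the set $U_i$ is contained in $\{\mathcal M(\mathbf 1_{U_j}|\nabla\varphi|)>2^{i-1}w\}$, with $\mathbf 1_{U_j}$ extended periodically. For $s_j:=\sum_{i\ge j}m_i$, the maximal inequality in $L^p$ now gives
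\[
s_0\lesssim1,\qquad s_{j+1}\le C(s_j-s_{j+1}+\delta).
\]
Iteration yields $m_j\lesssim2^{-\gamma j}+\delta$ for some $\gamma=\gamma(d,m,p,\Lambda)>0$.

We apply Assertion i) to $\varphi_j/(C2^jw)$. On the ball of radius $C2^jw$, the function $f$ has Lipschitz constant $O((2^jw)^{p-1})$. Together with \eqref{trunc} this gives
\[
Q_hf(F)\le Qf(F)+C\big(\delta+2^{-\gamma j}+2^{jp}|\log h|^{-1/16}\big)w^p .
\]
We let $\delta\downarrow0$ and optimize in $j$. Since $w^p\le Qf(F)$ by Jensen's inequality, the assertion follows with $\alpha=\gamma/(16(p+\gamma))$.
\end{proof}

\end{document}
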